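\documentclass[11pt,oneside]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Cone}{Cone}
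\DeclareMathOperator{\perf}{\mathbf{perf}}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}

\title{\bf Symplectic higher Auslander correspondence for isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract}. We prove that the Fukaya--Seidel category of every isolated hypersurface singularity is a category of filtered objects in the Fukaya--Seidel category of a hyperplane section. The graded pieces lie in a flag of subcategories whose ranks are given by the polar quotients. The geometry behind this is the handle attachment that Di Dedda used for the higher Auslander correspondence of type A, and we show that it realises the correspondence in all Dynkin types. We deduce that Fukaya--Seidel categories of isolated hypersurface singularities have trivial Hochschild cohomology, and we give an explicit tilting object for every isolated compound Du Val singularity.

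\tableofcontents

\section{Introduction}
\subsection{Main results}\label{sec:main}

Let $f:(\C^n\times\C,0)\to(\C,0)$ be an isolated hypersurface singularity, written in coordinates $(x,z)$ for which the \emph{hyperplane section} $g(x)=f(x,0)$ is also isolated. A generic linear choice of $z$ has this property. We write $\mu$ and $\nu$ for the Milnor numbers of $f$ and $g$.

The derived Fukaya--Seidel category $\F(f)$ of \cite{Sei08} has mostly been computed one family at a time. Examples include Brieskorn--Pham singularities \cite{FU}, invertible curve singularities \cite{HS}, cusp singularities \cite{Kea}, and power sums on symmetric products of $\C$. For this last family, Di Dedda \cite{DD}, building on \cite{DJL}, obtained Iyama's higher Auslander algebras of type A. She also realised the passage from one of these algebras to the next by a handle attachment, and expected this construction to extend beyond type A. We show that it does, and that every isolated hypersurface singularity arises from its hyperplane section by the same construction.

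Let $\cD_1,\dots,\cD_s$ be full subcategories, or single objects, of a triangulated $A_\infty$-category $\T$. We denote by $\Fil(\cD_1,\dots,\cD_s)$ the triangulated envelope of the category with objects $(X,k)$, for $X\in\cD_k$, and morphisms
\begin{equation}\label{eq:Fil}
\hom\big((X,k),(Y,l)\big)=\begin{cases}\hom_\T(X,Y)&\text{if }k\le l,\\ 0&\text{if }k>l.\end{cases}
\end{equation}
This is the category of filtered objects of $\T$ whose $k^{\text{th}}$ graded piece lies in the triangulated subcategory generated by $\cD_k$.

The $\nu$ critical values of $x\mapsto f(x,z)$, counted with multiplicity, are Puiseux series in $z$. Their orders $\rho_1,\dots,\rho_\nu$ are the \emph{polar quotients}. We set
\begin{equation}\label{eq:rk}
r_k:=\sum_{j=1}^{\nu}\min\big\{1,\max\{0,\rho_j-k\}\big\},\qquad k\ge1.
\end{equation}
The non-zero terms $r_1\ge\dots\ge r_s$ turn out to form a partition of $\mu$. Our main result is the following.

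\begin{theorem}[Proposition~\ref{prop:basis}, Theorem~\ref{thm:flag}]\label{thm:A}
The Milnor fibre of $f$, together with a distinguished collection of vanishing cycles, is obtained from a Morsification of $g$ by attaching $\mu$ handles along boundaries of Lefschetz thimbles. Moreover, $g$ has a distinguished collection of thimbles $(E_1,\dots,E_\nu)$ for which there is a quasi-equivalence
\[
\F(f)\simeq\Fil(\cD_1,\dots,\cD_s),\qquad \cD_k=\langle E_1,\dots,E_{r_k}\rangle\subset\F(g).
\]
\end{theorem}

Equivalently, let $A$ be the directed $A_\infty$-algebra of $(E_1,\dots,E_\nu)$, and let $e_k$ be the idempotent of its first $r_k$ objects. Then $\F(f)$ is the perfect derived category of the triangular matrix algebra $\bigoplus_{k\le l}e_lAe_k$. No homogeneity, non-degeneracy or reality assumption on $f$ is needed. The position of the flag $\cD_\bullet$ is not claimed to depend on the polar quotients alone. We read it off from the motion of the critical values in Section~\ref{sec:flag}.

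For weighted homogeneous singularities, the answer is built from orbits of the Serre functor $\Se$, as a higher Auslander algebra is.

\begin{corollary}\label{cor:helix}
Suppose that all polar quotients are equal, as happens when $f$ is weighted homogeneous in $(x,z)$. Then $g$ has a distinguished collection $(E_1,\dots,E_\nu)$ such that
\[
\F(f)\simeq\Fil(E_1,E_2,\dots,E_\mu),\qquad\text{where }E_{i+\nu}:=\Se^{-1}E_i.
\]
\end{corollary}

Theorem~\ref{thm:A} is a categorical form of Gabri\'elov's computation of intersection matrices from polar curves \cite{Gab}. The handle decomposition goes back to L\^e \cite{Le}, and our Floer-theoretic input is Seidel's dimensional induction \cite{Sei08}. The case $f=g+z^m$ is the construction of Futaki--Ueda \cite{FU}. The closest earlier work is that of Polishchuk--Varolgunes \cite{PV}. They conjectured a recursion of the shape of Corollary~\ref{cor:helix} for chain polynomials, proved its mirror, and sketched an argument on the symplectic side. We use the same linear Morsification, radial paths and projection as their sketch. For a general $f$ there is no symmetry, and the critical values occur at several scales and in clusters. Section~\ref{sec:equiv} deals with this.

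By induction on the number of variables, we obtain a rigidity theorem.

\begin{theorem}[Section~\ref{sec:HH}]\label{thm:B}
Every isolated hypersurface singularity $f$ satisfies $\HH^*(\F(f))=\kk$. In particular, $\F(f)$ has no non-trivial infinitesimal deformations or infinitesimal autoequivalences.
\end{theorem}

For higher Auslander algebras of type A, this vanishing is a theorem of Schroll--Solotar--Wen \cite{SSW}. In general, it is what one would predict from Seidel's conjectural relation between Hochschild cohomology and Floer cohomology of the monodromy \cite{Sei01}, together with McLean's vanishing theorem \cite{McL}. Our proof uses neither.

Suppose next that $g$ is a simple singularity. This covers all isolated compound Du Val singularities. Letting $z$ go once around a small circle defines a conjugacy class $\beta_f$ in the Artin group of $g$. To each positive word $\bi$ in the standard generators we attach a finite-dimensional algebra $B_\bi$ with an explicit multiplicative basis (Definition~\ref{def:B}).

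\begin{theorem}[Section~\ref{sec:cDV}]\label{thm:C}
If $g$ is simple, then $\beta_f$ is represented by a positive word, and for every such word $\bi$ there is a quasi-equivalence $\F(f)\simeq\perf(B_\bi)$. In particular, $\F(f)$ has a full strong exceptional collection and depends only on $\beta_f$.
\end{theorem}

In types D and E this includes singularities of corank three, to which the method of divides does not apply. We do not know whether $\F(f)$ has a tilting object for arbitrary $f$.

Finally, we confirm the expectation in \cite{DD}. We say that a Lefschetz fibration \emph{realises} an algebra $\Lambda$ if it has a distinguished collection of thimbles whose endomorphism algebra is $\Lambda$, concentrated in degree $0$.

\begin{theorem}[Section~\ref{sec:Aus}]\label{thm:D}
Let $\Lambda$ be a $d$-representation finite algebra, or more generally a $d$-complete algebra, realised by $\Phi:X\to\D$. Then its higher Auslander algebra is realised by a Lefschetz fibration whose fibre is obtained by attaching handles to $X$ along boundaries of thimbles. In particular, Iyama's whole tower of algebras over any Dynkin quiver is realised by iterating this construction.
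\end{theorem}

\begin{notation*}
As in \cite[Section~18]{Sei08}, $\kk$ is a field of characteristic different from $2$. In a semi-orthogonal decomposition $\langle\mathcal A,\mathcal B\rangle$ there are no morphisms from $\mathcal B$ to $\mathcal A$. Vanishing paths are ordered clockwise. Morphisms and loops are composed from right to left. We write $a\sim b$ when $a/b$ tends to $1$.
\end{notation*}

\section{Background}
\subsection{Higher Auslander--Reiten theory}\label{sec:AR}

Let $\Lambda$ be a finite-dimensional algebra of global dimension at most $d$, where $d\ge1$. Its Serre functor sends each indecomposable projective $P_i$ to the injective $I_i$. Put $\Se_d=\Se[-d]$ and $\tau_d=\Ext^d_\Lambda(-,\Lambda)^\vee$.

Iyama's \emph{$d$-complete} algebras \cite[Definition~1.11]{Iya} include the $d$-representation finite ones, and hence path algebras of Dynkin quivers for $d=1$. We need three of their properties.
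\begin{itemize}
\item Only finitely many of the modules $\tau_d^kI_i$ are non-zero. We write $M$ for their direct sum.
\item If $N$ is an indecomposable summand of $M$ with $\tau_dN\neq0$, then $\Ext^p_\Lambda(N,\Lambda)=0$ for $0<p<d$.
\item The algebra $\End_\Lambda(M)$ is $(d+1)$-complete \cite[Theorem~1.14]{Iya}.
\end{itemize}
We call $\End_\Lambda(M)$ the \emph{higher Auslander algebra} of $\Lambda$. Iyama calls it the cone. When $\Lambda$ is $d$-representation finite, $M$ is its $d$-cluster tilting module.

\begin{lemma}\label{lem:tau}
If $\Lambda$ is $d$-complete and $\tau_d^kI_i\ne0$, then $\tau_d^kI_i\cong\Se_d^kI_i$.
\end{lemma}

\begin{proof}
By induction on $k$, it suffices to show that $N^*:=\Hom_\Lambda(N,\Lambda)$ vanishes for $N$ as in the second property. Let $Q_\bullet$ be the minimal projective resolution of $N$. The complex $Q_0^*\to\dots\to Q_d^*$ is exact away from its ends. So the image of its first map is a $d^{\text{th}}$ syzygy, and is projective. Hence $N^*$ is a summand of $Q_0^*$, and $N$ has $N^{**}$ as a projective summand. Since $N$ is indecomposable and not projective, $N^*=0$.
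\end{proof}

\subsection{Categories of filtered objects}

We freely replace $A_\infty$-categories by quasi-equivalent dg categories. Forgetting the index in \eqref{eq:Fil} defines a functor $\tot:\Fil(\cD_0,\dots,\cD_s)\to\T$. We denote its kernel by $\K(\cD_0,\dots,\cD_s)$.

\begin{lemma}\label{lem:merge}
Suppose that $\Hom^*(\cD_{k+1},\cD_k)=0$. Then replacing the two entries $\cD_k,\cD_{k+1}$ by the single entry $\langle\cD_k,\cD_{k+1}\rangle$ changes neither $\Fil$ nor $\K$.
\end{lemma}

\begin{proof}
The functor which identifies the indices $k$ and $k+1$ is cohomologically fully faithful. Its image generates, and it commutes with $\tot$.
\end{proof}

\begin{lemma}\label{lem:rotate}
There are quasi-equivalences
\[
\K(\T,\cD_1,\dots,\cD_s)\simeq\Fil(\cD_1,\dots,\cD_s),\qquad
\K(\cD_0,\dots,\cD_s)\simeq\K(\cD_s,\cD_0,\dots,\cD_{s-1}).
\]
\end{lemma}

\begin{proof}
We may assume that each $\cD_k$ is triangulated. Consider diagrams $X_s\to\dots\to X_0$ in $\T$, and put $X_{s+1}=0$ and $\gr_k=\Cone(X_{k+1}\to X_k)$. Identify $(X,k)$ with the diagram which equals $X$ in positions at most $k$ and vanishes elsewhere. These diagrams have the morphisms \eqref{eq:Fil}. They give a semi-orthogonal decomposition into $s+1$ copies of $\T$, with component functors $\gr_k$. So $\Fil$ consists of the diagrams with $\gr_k\in\cD_k$ for all $k$, and $\K$ consists of those which also have $X_0=0$. The first claim follows.

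For the second, apply the rotation $X'_l=\Cone(X_s\to X_{l-1})$, for $1\le l\le s$, to diagrams with $X_0=0$. This is the usual paracyclic autoequivalence of the Waldhausen construction. The new graded pieces are $\gr_s[2],\gr_0,\dots,\gr_{s-1}$.
\end{proof}

\subsection{Fukaya--Seidel categories}

Our Lefschetz fibrations $\pi:X\to\D$ are exact and graded, with base point on the positive real axis. For a singularity we use a Morsification on a small ball or polydisc, with the usual modifications near the boundary; see \cite[Section~2]{Kea}. Suspension does not change the directed category of a distinguished collection \cite{Sei10}. We therefore assume that all fibres have real dimension at least $4$, adding squares of new variables to $f$ and $g$ when necessary. We use the following results from \cite{Sei08}.

\begin{enumerate}[(F1)]
\item The isotopy class of a vanishing path determines an object of $\F(\pi)$ up to shift, its thimble. A distinguished collection of thimbles is a full exceptional collection. Its $A_\infty$-algebra is the directed algebra of the corresponding vanishing cycles. Hurwitz moves act by mutations (Sections 18e--18j).
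\item The Fukaya category of closed exact branes in $X$ is a full subcategory of $\F(\pi)$. A closed brane has no morphisms to a thimble disjoint from it. Suppose that a matching path is isotopic to the concatenation of two vanishing paths which meet only at the base point, with thimbles $D,\Delta$ in clockwise order. For suitable gradings, its matching sphere $\Upsilon$ lies in an exact triangle $\Upsilon\to D\to\Delta\to\Upsilon[1]$ (Sections 18e--18i, Proposition 18.21).
\item Every finite sequence of framed exact Lagrangian spheres in an exact symplectic manifold is a distinguished collection of vanishing cycles of a Lefschetz fibration with that fibre (Section 16e).
\item In a Lefschetz bifibration, two critical values of the auxiliary fibration on the fibre collide at the end of a vanishing path. Transport the short arc between them back to the base point. The result is a matching path, whose matching sphere is the vanishing cycle (Lemma 16.15).
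\end{enumerate}

Up to shifts, the Serre functor acts on a full exceptional collection by a full twist of mutations. By (F1), it preserves the class of distinguished collections of thimbles.

A \emph{lasso} is an embedded disc in the base together with an arc joining it to the base point, where the arc and the boundary of the disc avoid the critical values. The thimbles which follow the arc and then stay in the disc generate a subcategory of $\F(\pi)$. By (F1), this is the Fukaya--Seidel category of the fibration over the disc, and it depends only on the isotopy class of the lasso. Disjoint lassos, in clockwise order, give a semi-orthogonal decomposition of the category of the lasso obtained by joining them.

\subsection{Polar quotients}\label{sec:polar}

Write $g_z=f(\cdot,z)$, and let $u_1(z),\dots,u_\nu(z)$ be its critical values. Along the corresponding branches of critical points we have $u_j'=\partial_zf$. Since $f$ has an isolated critical point at the origin, it follows that $u_j\not\equiv0$ and $\rho_j>1$. The curve
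\[
C=\Big\{(z,u)\ \Big|\ \prod_j\big(u-u_j(z)\big)=0\Big\}
\]
is the discriminant of the map $(z,f)$. We use two classical facts \cite{Le,Tei}. First,
\begin{equation}\label{eq:Teissier}
\textstyle\sum_j\rho_j=\mu+\nu.
\end{equation}
Second, if $z$ is a generic linear form, then every $\rho_j$ is at least the multiplicity of $f$, and hence at least $2$.

\begin{lemma}\label{lem:Morse}
Without changing $g$, the polar quotients, or the right equivalence class of $f$, we may assume that $g_z$ is a Morse function with distinct critical values for all small $z\neq0$.
\end{lemma}

\begin{proof}
Consider the pairs $(z,\lambda)$, with $\lambda$ a linear form in $x$, for which $g_z+\lambda$ does not have this property. They form a proper analytic germ. For generic $\lambda_0$ and any $N$, the curve $(z,z^N\lambda_0)$ is not contained in it. Replace $f$ by $f+z^N\lambda_0(x)$ with $N$ large. Finite determinacy shows that the right equivalence class is unchanged. The polynomial $\prod_j(u-u_j)$ changes by a multiple of $z^N$, so its Newton polygon is unchanged.
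\end{proof}

We make this assumption from now on. It does not change the class $\beta_f$ in Theorem~\ref{thm:C}, because $\prod_ju_j$ stays non-zero on a small circle while the perturbation is turned on.

\section{Symplectic higher Auslander correspondence beyond type A}\label{sec:Aus}

We first put the construction of \cite{DD} in a form which allows an arbitrary sequence of thimbles.

\begin{definition}\label{def:ext}
Let $\pi:\Sigma\to\D$ be a Lefschetz fibration, let $U\subset\D$ be a smaller concentric disc, and let $\Phi:X\to U$ be the restriction of $\pi$. Suppose that there are $m$ critical values outside $U$, with arguments $2\pi>\theta_1>\dots>\theta_m>0$. Suppose also that for each $a$ we are given a matching sphere $\Upsilon_a$, whose matching path runs radially from the $a^{\text{th}}$ of these values to $\partial U$ and then stays in $U$.

Let $D_a$ be the thimble of $\Phi$ whose path follows $\partial U$ counter-clockwise from argument $0$ to $\theta_a$, and then follows this matching path inwards. We call $(\Sigma;\Upsilon_1,\dots,\Upsilon_m)$ a \emph{handle extension} of $\Phi$ along $(D_1,\dots,D_m)$. We use the same name if this description holds after an isotopy of the base.
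\end{definition}

Thus $\Sigma$ is obtained from $X$ by attaching a handle along each $\partial D_a$, and $\Upsilon_a$ is the union of $D_a$ and the core of its handle. A handle extension exists along every sequence of thimbles. Indeed, apply (F3) to a distinguished collection of vanishing cycles of $\Phi$ followed by $\partial D_1,\dots,\partial D_m$.

Let $\Delta_a$ be the thimble whose path runs along the real axis almost to $U$, goes counter-clockwise around $U$ to the argument $\theta_a$, and then runs outwards. By (F1),
\begin{equation}\label{eq:SOD}
\F(\pi)=\langle\F(\Phi),\Delta_1,\dots,\Delta_m\rangle.
\end{equation}

\begin{proposition}\label{prop:ext}
In the setting of Definition~\ref{def:ext}, let $\Phi^+$ be a Lefschetz fibration with fibre $\Sigma$ and distinguished vanishing cycles $(\Upsilon_1,\dots,\Upsilon_m)$. There is a quasi-equivalence
\[
\F(\Phi^+)\simeq\Fil(D_1,\dots,D_m)
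\]
which sends the $a^{\text{th}}$ thimble to $(D_a,a)$.
\end{proposition}

\begin{proof}
Let $p:\F(\pi)\to\F(\Phi)$ be the left adjoint of the inclusion in \eqref{eq:SOD}. By (F2), there are triangles $\Upsilon_a\to D_a\to\Delta_a\to\Upsilon_a[1]$, so $p(\Upsilon_a)=D_a$.

Let $a<b$. The path of $\Delta_b$ stays outside $U$, at arguments at most $\theta_b<\theta_a$. It therefore misses the matching path of $\Upsilon_a$, and $\Hom^*(\Upsilon_a,\Delta_b)=0$. Hence $p$ induces isomorphisms
\[
\Hom^*(\Upsilon_a,\Upsilon_b)\cong\Hom^*(\Upsilon_a,D_b)\cong\Hom^*(D_a,D_b).
\]
So $p$ restricts to a quasi-isomorphism between the directed $A_\infty$-categories of the sequences $(\Upsilon_a)$ and $(D_a)$. The first generates $\F(\Phi^+)$ by (F1). The second generates $\Fil(D_1,\dots,D_m)$, because each $D_a$ is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Identify $\F(\Phi)$ with $\perf(\Lambda)$, so that the given thimbles are the projectives $P_i$. By Lemma~\ref{lem:tau}, the summands of $M$ are the objects $M_{k,i}=\Se_d^kI_i$ for $0\le k<m_i$ and suitable integers $m_i$. They are shifts of $\Se^{k+1}P_i$, and so they are thimbles. Order them by decreasing $k$, and for fixed $k$ by increasing $i$.

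For $k\ge l$, we have $\Hom^*(M_{k,i},M_{l,j})=\Hom^*(M_{k-l,i},I_j)$. This lies in degree $0$, since $I_j$ is injective. It vanishes if $k=l$ and $i>j$. For $k<l$, we have
\[
\Hom^0(M_{k,i},M_{l,j})=\Hom^0\big(P_i[d],M_{l-k-1,j}\big)=0.
\]
The directed algebra of this sequence is therefore $\End_\Lambda(M)$, concentrated in degree $0$. Take a handle extension of $\Phi$ along the sequence, and let $\Phi^+$ be given by (F3). It realises $\End_\Lambda(M)$ by Proposition~\ref{prop:ext}.

This algebra is $(d+1)$-complete, so we can iterate. The simple singularity of type $Q$ has Fukaya--Seidel category $\perf(\kk Q)$ \cite[Section~3]{Sei01}. It realises $\kk Q$ for every orientation, since mutations act transitively on full exceptional collections up to shift \cite{Rin}. This starts the tower.
\end{proof}

\section{The derived equivalence \texorpdfstring{$\F(f)\simeq\Fil(\cD_1,\dots,\cD_s)$}{F(f) = Fil}}\label{sec:equiv}

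In Sections~\ref{sec:Mors} and \ref{sec:basis} we show that the Milnor fibre of $f$ is a handle extension. In Section~\ref{sec:flag} we rearrange the attaching thimbles into a flag.

\subsection{A Morsification of \texorpdfstring{$f$}{f}}\label{sec:Mors}

We work over a fixed small disc $\D$ in the $z$-plane. For a small $\delta\in\C^*$, set
\[
h=z-f/\delta,\qquad h_j(z)=z-u_j(z)/\delta.
\]
Up to a scalar, $h$ is the perturbation $f-\delta z$ of $f$. Its fibre $\Sigma_\zeta=h^{-1}(\zeta)$ lies over the line $L_\zeta=\{u=\delta(z-\zeta)\}$. The projection $z:\Sigma_\zeta\to\D$ has critical values
\[
P_\zeta=\{z\mid h_j(z)=\zeta\text{ for some }j\},
\]
which we identify with $C\cap L_\zeta$. By \eqref{eq:Teissier}, there are $\mu+\nu$ of them, counted with multiplicity. Away from the origin, the curve $C$ is smooth and the map $(z,f)$ has only fold singularities. The origin lies over $\zeta=0$, which all our paths will avoid. Along these paths we can thus apply (F4) to the pair $(h,z)$.

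We fix the argument of $\delta$, then take $|\delta|$ small, and finally take $r>0$ small depending on $\delta$. Near a ray $\arg z=\theta$, the branches $u_j$ are single valued. Write $u_j\sim c_jz^{\rho_j}$ and
\[
w_{jk}(z):=\frac{u_k(z)-u_j(z)}{\delta z},\qquad k\ne j.
\]
Each $w_{jk}$ is a non-zero Puiseux series, so its argument has a limit as $z\to0$ along the ray.

\begin{definition}
A \emph{resonance} is a pair $a=(\theta,j)$ for which $c_jz^{\rho_j-1}/\delta$ is real and positive on the ray $\arg z=\theta$. We denote by $o_a$ the point of the ray where this expression equals $1$.
\end{definition}

As $z$ goes once around the origin, the argument of $c_jz^{\rho_j-1}$ increases by $2\pi(\rho_j-1)$, and the branches are permuted. So there are $\sum_j(\rho_j-1)=\mu$ resonances.

\begin{lemma}\label{lem:asymp}
The following statements hold.
\begin{enumerate}[i.]
\item The function $h$ has one non-degenerate critical point for each resonance $a=(\theta,j)$, and no others. The critical values $\zeta_a$ are distinct and non-zero. There is an arc $\gamma_a$ from $0$ to a point $z_a\sim o_a$, which $h_j$ folds onto the segment $[0,\zeta_a]$. As $\delta\to0$, both $\arg\zeta_a$ and the tangent directions of $\gamma_a$ converge uniformly to $\theta$.
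\item Let $a=(\theta,j)$ and $b=(\theta,k)$ be distinct resonances with $u_j\sim u_k$. There are constants $\kappa,\kappa'>0$ such that, as $\delta\to0$,
\begin{equation}\label{eq:outer}
\zeta_b/\zeta_a-1\sim-\kappa\,w_{jk}(o_a),\qquad z_b/z_a-1\sim-\kappa'w_{jk}(o_a).
\end{equation}
\item Let $|\zeta|=r$. Then $P_\zeta$ consists of $\mu$ outer points, which tend to the $z_a$ as $r\to0$, and $\nu$ inner points, which lie in $U=\{|z|\le2r\}$. In the coordinate $v=z/\zeta-1$, the inner points satisfy
\begin{equation}\label{eq:inner}
v_j\sim\frac{u_j(\zeta)}{\delta\zeta},\qquad v_k-v_j\sim w_{jk}(\zeta)\qquad\text{as }r\to0.
\end{equation}
The restriction $\Phi$ of $z:\Sigma_r\to\D$ to $U$ is deformation equivalent to the Morsification $g_r$ of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=z/o_a$. As $\delta\to0$, the function $h_j/o_a$ converges to $y-y^{\rho_j}$. The convergence is $C^1$ on a closed sector around $[0,1]$, and holomorphic in its interior. The limit folds $[0,1]$ onto a positive segment at one non-degenerate critical point. This gives $\zeta_a$, $\gamma_a$ and $z_a$, with the stated limits. Since $g_z$ is Morse, a non-degenerate critical point of $h_j$ gives one of $h$. We have found $\mu$ critical points in this way, so there are no others.

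For (ii), consider $(1-t)h_j+th_k$ for $t\in[0,1]$. Its $t$-derivative is $-z\,w_{jk}(z)$, and it has the same rescaled limit. Its critical point is asymptotic to a positive multiple of $o_a$. Its $z$-derivative at the zero near $o_a$ tends to $1-\rho_j<0$. Differentiating the critical value and this zero in $t$, and then integrating, gives \eqref{eq:outer}. In particular, $\zeta_a\ne\zeta_b$. For any other pair of resonances, the ratio $\zeta_b/\zeta_a$ does not tend to $1$. This completes (i).

For (iii), the inner points solve $p_j=\zeta+u_j(p_j)/\delta$. Since $u_j'\to0$, this equation has a unique solution $p_j\sim\zeta$. Subtracting two such equations gives
\[
(p_k-p_j)(1+o(1))=(u_k-u_j)(p_k)/\delta,
\]
and \eqref{eq:inner} follows. Together with the points near the $z_a$, this accounts for all $\mu+\nu$ points of $P_\zeta$.

Finally, consider the discs $\{(z,u)=(r+trv,\delta rv)\mid|v+1|\le2\}$ for $t\in[0,1]$. The same argument shows that each meets $C$ transversely in exactly $\nu$ interior points. The fibration over this disc is $\Phi$ for $t=1$, and $g_r$ for $t=0$.
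\end{proof}

We next arrange the following genericity condition.
\begin{enumerate}
\item[(G)] No resonance has direction $0$. For every resonance $(\theta,j)$ and every $k\neq j$, the limiting argument of $w_{jk}$ along the ray is not $0$. If $u_k\sim u_j$, it is not $\pi$ either.
\end{enumerate}
The resonant directions are determined by $(\rho_j-1)\theta\equiv\arg\delta-\arg c_j$. If $u_k-u_j$ has order different from $\rho_j$, then the limiting argument of $w_{jk}$ is a non-constant affine function of $\arg\delta$. A generic choice of $\arg\delta$ therefore deals with these pairs, and with the direction $0$. If the order equals $\rho_j$, then $\lambda=\lim u_k/u_j$ is finite and different from $1$, and the limiting argument is $\arg(\lambda-1)$. So (G) can fail only when some such $\lambda$ is real and greater than $1$.

To remove this case, multiply each $u_j$ by a generic constant close to $1$, depending only on the monodromy orbit of its leading term. Leading terms in a single orbit differ by roots of unity, so afterwards no such $\lambda$ remains. This deforms $C$ through reduced curves, preserving the orders of all $u_j$ and $u_j-u_k$. The estimates in Lemma~\ref{lem:asymp} hold uniformly along the deformation. Hence the values $\zeta_a$ stay distinct and non-zero, and the configurations $P_\zeta$ move by isotopies. Below we only compute isotopy classes of vanishing paths, matching paths and lassos. We can compute these for the deformed curve and carry them back to $C$. So we assume (G) from now on.

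Condition (G) has the following consequence:
\begin{equation}\label{eq:same}
\text{if $(\theta,j)$ and $(\theta,k)$ are both resonances, then $u_j\sim u_k$.}
\end{equation}
Otherwise, one of $w_{jk}$ and $w_{kj}=-w_{jk}$ would have limiting argument $0$.

\subsection{A distinguished basis for \texorpdfstring{$f$}{f}}\label{sec:basis}

By (G), \eqref{eq:outer} and \eqref{eq:same}, the arguments of the $\zeta_a$ are pairwise distinct. The same holds for the $z_a$, and the two sets of arguments occur in the same order. We number the resonances $1,\dots,\mu$ so that these arguments decrease within $(0,2\pi)$. For two resonances with the same direction, \eqref{eq:outer} gives
\begin{equation}\label{eq:order}
(\theta,j)\text{ precedes }(\theta,k)\quad\Longleftrightarrow\quad\im w_{jk}>0\text{ along the ray}.
\end{equation}

Take $\zeta=r$ as base point, joined to the boundary along the positive real axis. The $a^{\text{th}}$ vanishing path follows the circle $|\zeta|=r$ counter-clockwise to the argument of $\zeta_a$, and then runs radially to $\zeta_a$. After pushing these paths slightly apart, we obtain a distinguished collection in the order just fixed.

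As $\zeta=re^{i\theta}$ moves around the circle, the inner points $v_j(\theta)$ move in the fixed disc $|v+1|\le2$, which has base point $v=1$. For a resonance $a$ with branch $j$, take the horizontal ray going to the right from $v_j$ at the time $\theta=\arg\zeta_a$. Transport it along the motion to the time $\theta=0$. Let $D_a\in\F(\Phi)=\F(g)$ be the resulting thimble.

\begin{proposition}\label{prop:basis}
The fibre $\Sigma_r$, with the vanishing cycles of these paths, is a handle extension of $\Phi$ along $(D_1,\dots,D_\mu)$. In particular, $\F(f)\simeq\Fil(D_1,\dots,D_\mu)$.
\end{proposition}

\begin{proof}
Let $a=(\theta,j)$, and let $\zeta$ lie on the radial part of the $a^{\text{th}}$ path. Consider the sub-arc of $\gamma_a$ which $h_j$ maps to $[\zeta,\zeta_a]$. It joins two points of $P_\zeta$, and it shrinks to a point as $\zeta\to\zeta_a$. Suppose that it contains a point $z$ with $h_k(z)=\zeta$ for some $k\ne j$. Then
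\[
z\,w_{jk}(z)=h_j(z)-h_k(z)=h_j(z)-\zeta\in\mathbb R_{\ge0}\,\zeta_a.
\]
Both $\arg z$ and $\arg\zeta_a$ are close to $\theta$, so this contradicts (G). By (F4), the sub-arc is the matching path for every such $\zeta$.

Now let $|\zeta|=r$. The matching path joins the $j^{\text{th}}$ inner point to the $a^{\text{th}}$ outer point. By Lemma~\ref{lem:asymp}, it lies in a thin rhombus having these two points as opposite vertices. If the acute angle of the rhombus is a sufficiently small constant, then the rhombus contains no other point of $P_\zeta$. For inner points this follows from (G) and \eqref{eq:inner}. For outer points with the same limiting direction it follows from (G), \eqref{eq:outer} and \eqref{eq:same}. The remaining outer points lie in other directions.

We can therefore isotope the matching path inside the rhombus so that it consists of the horizontal ray in the coordinate $v$, a short piece of $\partial U$, and a radial segment to the outer point.

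Finally, move $\zeta$ back along the circle to $r$. The outer points barely move, while the coordinate $v$ on $U$ rotates. This rotation adds a piece of $\partial U$ to the matching path, and that piece cancels the one traversed in Definition~\ref{def:ext}. The thimble attached to this matching path is therefore $D_a$. The last claim follows from Proposition~\ref{prop:ext}.
\end{proof}

\subsection{The flag}\label{sec:flag}

\begin{theorem}\label{thm:flag}
There is a distinguished collection $(E_1,\dots,E_\nu)$ in $\F(g)$ such that $\F(f)\simeq\Fil(\cD_1,\dots,\cD_s)$, where $\cD_k=\langle E_1,\dots,E_{r_k}\rangle$.
\end{theorem}

\begin{proof}
Put $\theta=2\pi(1-t)$, so that the thimbles $D_1,\dots,D_\mu$ occur in order of increasing $t\in[0,1]$. Group the branches with equal leading terms into \emph{clusters}. By \eqref{eq:inner}, the points of a cluster $p$ stay in a disc of radius $o(R_p)$ around
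\[
q_p(t)=R_p\,e^{-2\pi i(\phi_p+\ell_pt)},\qquad \ell_p=\rho_p-1>0,\quad 0<\phi_p<1.
\]
For small $r$ these discs are disjoint, and $\ell_p>\ell_{p'}$ implies $R_p<R_{p'}$.

Resonances occur when some $q_p$ crosses the positive real axis. By \eqref{eq:same}, only one cluster crosses at a time. The thimbles belonging to this crossing are the horizontal rays from the points of the cluster. They are taken at slightly different times, but by (G) and \eqref{eq:inner} none of the rays passes through another point in between. By \eqref{eq:order}, they are ordered from bottom to top, which is the clockwise order at the base point. So they form a distinguished collection for the lasso consisting of the disc of the cluster and the real axis. We call the category of this lasso the \emph{block} of the crossing.

By Proposition~\ref{prop:basis} and Lemma~\ref{lem:merge}, $\F(f)$ is obtained by applying $\Fil$ to the sequence of blocks. This sequence depends only on the motion of the points $q_p$. The point $q_p$ crosses the axis $m_p=\lfloor\phi_p+\ell_p\rfloor$ times. We now simplify the motion.

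\emph{Step 1: sorting the radii.} Suppose that $q_p$ and $q_{p'}$ have the same argument at some time. Then $\ell_p\ne\ell_{p'}$, because no ratio of leading coefficients is real and greater than $1$. Say $\ell_p>\ell_{p'}$, so that $R_p<R_{p'}$. The function $(\phi_p+\ell_pt)-(\phi_{p'}+\ell_{p'}t)$ is increasing, starts above $-1$, and takes an integer value. Its final value is therefore non-negative, and $m_p\ge m_{p'}$.

Choose new, pairwise distinct radii, ordered from the inside by decreasing $m_p$, and by decreasing $\ell_p$ when the $m_p$ agree. Any two points which ever share an argument keep their radial order. So linear interpolation between the old and new radii causes no collision, and it does not change the blocks. We may thus assume that the radii are distinct and that $m_p>m_{p'}$ implies $R_p<R_{p'}$.

\emph{Step 2: changing the times.} The points now move on disjoint circles. We may therefore replace each angle $\phi_p+\ell_pt$ by any increasing function with the same initial and final values. Along a generic interpolation, the sequence of blocks changes only when two consecutive crossings by different points exchange their order. At that moment, consider a thin lasso along the real axis which contains both points. In either order, the two blocks form a semi-orthogonal decomposition of its category, because the point which crosses first lies below the other. By Lemma~\ref{lem:merge}, the category $\Fil$ does not change.

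\emph{Step 3: merging.} Fix times $0<t_1<t_2<\dots<1$. Arrange that the clusters with $m_p\ge k$ make their $k^{\text{th}}$ crossings in a short interval around $t_k$, during which they rotate rigidly with slightly different arguments. Let $O_k$ be a round disc about $0$ containing exactly these clusters. It exists by Step 1. The blocks of these crossings form a semi-orthogonal decomposition of the category $\cD_k$ of the lasso consisting of $O_k$ and the real axis. Lemma~\ref{lem:merge} gives $\F(f)\simeq\Fil(\cD_1,\cD_2,\dots)$.

After the time $t_k$, no cluster outside $O_k$ crosses the positive real axis. So $\cD_k$ is also the category of this lasso in the final configuration. These lassos are nested. We obtain $(E_1,\dots,E_\nu)$ by choosing a distinguished collection for the smallest lasso and extending it to each larger one in turn.

It remains to compute the rank of $\cD_k$. This is the number of branches $j$ with $\phi_j\ge k+1-\rho_j$. Fix a polar quotient $\rho$, with denominator $b$ in lowest terms. Monodromy permutes the branches of order $\rho$, so the multiset of their angles $\phi_j$ is invariant under translation by $1/b$ modulo $1$. It avoids $\frac1b\Z$ by (G). Since $k+1-\rho\in\frac1b\Z$, the proportion of these branches with $\phi_j\ge k+1-\rho$ is exactly $\min\{1,\max\{0,\rho-k\}\}$. Summing over $\rho$ gives \eqref{eq:rk}.
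\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:helix}]
Write $\mu=m\nu+r'$ with $0\le r'<\nu$. By \eqref{eq:rk}, the flag consists of $m$ copies of $\F(g)$, followed by the span of the first $r'$ objects of a distinguished collection. Let $(E_1,\dots,E_\nu)$ be the image of that collection under $\Se^m$. Grouping $E_1,\dots,E_\mu$ into consecutive runs of length $\nu$, and applying Lemma~\ref{lem:merge}, gives the same flag.
\end{proof}

\begin{example}
Let $f=f_e+z^{e+m}$, where $m\ge1$, the form $f_e$ is homogeneous of degree $e$, and $z$ is generic. Suppose that the projective hypersurface $V=\{f_e=0\}$ has isolated singularities. The branches coming from singular points of $V$ have polar quotient $e+m$, and all the others have polar quotient $e$. The flag therefore consists of $e-1$ copies of $\F(g)$, followed by $m$ copies of the subcategory $\bigoplus_{p\in\operatorname{Sing}V}\F(V,p)$. This applies in particular to superisolated singularities of this form, with any tangent cone.
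\end{example}

\subsection{Hochschild cohomology}\label{sec:HH}

\begin{lemma}\label{lem:HH}
If $\cD_1\supset\dots\supset\cD_s$, then $\HH^*(\Fil(\cD_1,\dots,\cD_s))\cong\HH^*(\cD_1)$.
\end{lemma}

\begin{proof}
Let $\mathcal G_s$ be the category \eqref{eq:Fil}, with $s\ge2$. It is the triangular gluing of $\mathcal G_{s-1}$ and $\cD_s$ along a bimodule $N$. There is a long exact sequence \cite[Section~4]{Kel}
\[
\dots\to\HH^*(\mathcal G_s)\to\HH^*(\mathcal G_{s-1})\oplus\HH^*(\cD_s)\to\Ext^*(N,N)\to\cdots.
\]
Since $\cD_s\subset\cD_{s-1}$, the bimodule $N$ is represented by the fully faithful functor $Y\mapsto(Y,s-1)$. By the Yoneda lemma, the map $\HH^*(\cD_s)\to\Ext^*(N,N)$ is an isomorphism. Hence $\HH^*(\mathcal G_s)\cong\HH^*(\mathcal G_{s-1})$. The claim follows by induction and Morita invariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In one variable, $\F(f)$ is the derived category of a quiver of type A, and the claim is well known. In more variables, choose $z$ generic. Then all $\rho_j\ge2$, so $r_1=\nu$ and $\cD_1=\F(g)$. Theorem~\ref{thm:flag} and Lemma~\ref{lem:HH} give $\HH^*(\F(f))\cong\HH^*(\F(g))$. We conclude by induction on the number of variables.
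\end{proof}

\section{A tilting object for compound Du Val singularities}\label{sec:cDV}

In this section, $g$ is simple. Let $W$ be its Weyl group, with complex reflection representation $\mathfrak h$. Number the vertices of the Dynkin diagram by $1,\dots,\nu$, listing one class of a bipartition first. The base of the semiuniversal deformation of $g$ is $\mathfrak h/W$. The complement of the discriminant has the Artin group as its fundamental group \cite{Bri}, with standard generators $\sigma_1,\dots,\sigma_\nu$. The family $\{g_z=0\}$ defines a map $(\D,0)\to(\mathfrak h/W,0)$, and $\beta_f$ is the class of the image of $\partial\D$.

\subsection{The algebra of a positive word}

Each vanishing path for $g$ has a \emph{meridian} in the Artin group. This is the loop which follows the path, goes counter-clockwise around its end, and returns. Classically, there is a distinguished collection whose meridians are $\sigma_1,\dots,\sigma_\nu$; see \cite[Sections~7 and 8]{Bes15}. Let $L_1,\dots,L_\nu$ be its thimbles.

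In the derived category of a Dynkin quiver, the morphisms between two indecomposable objects lie in a single degree. So for $i\ne j$, the space $\Hom^*(L_i,L_j)$ is one-dimensional if $i<j$ are adjacent, and is zero otherwise. As the diagram is a tree, we can grade the $L_i$ so that all these morphisms have degree $0$.

\begin{definition}\label{def:B}
Let $\bi=(i_1,\dots,i_\ell)$ be a word in $\{1,\dots,\nu\}$. For a position $a$, let $a^\circ$ be the first position carrying the same letter. On the set of positions with $a^\circ<a$, write $a\rightsquigarrow b$ if one of the following holds:
\begin{itemize}
\item $i_a=i_b$ and $a\le b$;
\item $i_a<i_b$ are adjacent, and the intervals $[a^\circ,a]$ and $[b^\circ,b]$ overlap without being nested.
\end{itemize}
The algebra $B_\bi$ has a basis element $x_{ba}$ for each pair $a\rightsquigarrow b$. We set $x_{cb}x_{ba}=x_{ca}$ if $a\rightsquigarrow c$. All other products of basis elements are zero.
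\end{definition}

For example, the word $(1,2,1,2,1,2)$, which belongs to $x^3+z^3$, gives the commutative square. Related quivers and algebras are attached to words in \cite{BFZ,ART}.

\begin{proposition}\label{prop:tilt}
For every word $\bi$, we have $\K(L_{i_1},\dots,L_{i_\ell})\simeq\perf(B_\bi)$.
\end{proposition}

\begin{proof}
Let $P_1\subset\dots\subset P_\ell$ be the indecomposable projectives of the linearly oriented $A_\ell$ quiver. Then $\Fil(L_{i_1},\dots,L_{i_\ell})$ is the subcategory of $\F(g)\otimes\perf(A_\ell)$ generated by the objects $L_{i_a}\otimes P_a$. Grouping these by letter gives a semi-orthogonal decomposition with components $L_i\otimes\langle P_a\mid i_a=i\rangle$.

The functor $\tot$ maps the $i^{\text{th}}$ component to $\langle L_i\rangle$. The latter subcategories are also semi-orthogonal. Hence $\tot$ kills an object exactly when it kills each of its components. Within a component, $\tot$ sends all generators to $L_i$ and all inclusions between them to the identity. It follows that $\K$ is generated by the objects
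\[
T_a=L_{i_a}\otimes(P_a/P_{a^\circ}),\qquad a^\circ<a.
\]

For an $A_\ell$-module $N$, the complex $\hom(P_a/P_{a^\circ},N)$ is $N_a\to N_{a^\circ}$, in degrees $0$ and $1$. The module $P_b/P_{b^\circ}$ is supported on $(b^\circ,b]$. Therefore
\[
\Hom^*(P_a/P_{a^\circ},P_b/P_{b^\circ})=\begin{cases}\kk&\text{if }a^\circ\le b^\circ<a\le b,\\ \kk[-1]&\text{if }b^\circ<a^\circ\le b<a,\\ 0&\text{otherwise.}\end{cases}
\]
So $\Hom^*(T_a,T_b)$ is one-dimensional if $a\rightsquigarrow b$, and is zero otherwise. The same complexes show that the canonical generators compose as in Definition~\ref{def:B}.

For equal letters, the degree is $0$. For adjacent letters $i<j$, it is $0$ or $1$ according to whether $i$ or $j$ appears first in $\bi$. It thus depends only on the edge of the Dynkin diagram. Since the diagram is a tree, we can shift the $T_a$, letter by letter, so that all degrees vanish. They then form a full strong exceptional collection with endomorphism algebra $B_\bi$.
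\end{proof}

\subsection{Dependence on the braid}

Put $\bc=\sigma_1\cdots\sigma_\nu$, and let $c$ be its image in $W$. Bessis' \emph{dual braid monoid} $\mathsf M$ has one generator for each reflection in $W$. It has the relation $t\cdot t'=(tt't)\cdot t$ whenever $(t,t')$ begins a shortest factorisation of $c$ into reflections. By \cite[Sections~1.6 and 2]{Bes03}, Hurwitz moves act transitively on these factorisations, and $\mathsf M$ embeds in the Artin group as a Garside monoid with Garside element $\bc$. The simple reflections map to the $\sigma_i$.

Every distinguished collection is obtained from $(L_1,\dots,L_\nu)$ by Hurwitz moves. So the meridian of every vanishing path is a generator $t$ of $\mathsf M$. By Gabriel's theorem, its thimble $L_t$ is determined by $t$ up to shift. By transitivity, each defining relation of $\mathsf M$ is the mutation of an exceptional pair of thimbles. Lemma~\ref{lem:merge} now shows that
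\[
\K(w):=\K(L_{t_1},\dots,L_{t_\ell}),\qquad w=t_1\cdots t_\ell\in\mathsf M,
\]
is independent of the factorisation of $w$. By Lemma~\ref{lem:rotate},
\begin{equation}\label{eq:cyclic}
\K(ww')\simeq\K(w'w)\qquad\text{for all }w,w'\in\mathsf M.
\end{equation}

\begin{lemma}\label{lem:conj}
If $w\in\bc\,\mathsf M$ and $w'\in\mathsf M$ are conjugate in the Artin group, then $\K(w)\simeq\K(w')$.
\end{lemma}

\begin{proof}
We use two facts about conjugacy in Garside monoids \cite{EM,Pic}.

First, suppose that an element of $\mathsf M\setminus\bc\,\mathsf M$ is conjugate to an element of $\bc\,\mathsf M$. Then repeatedly moving the first factor of its normal form to the end eventually brings it into $\bc\,\mathsf M$. By \eqref{eq:cyclic}, we may therefore assume that $w'\in\bc\,\mathsf M$.

Second, two conjugate elements of $\bc\,\mathsf M$ are joined by a chain within $\bc\,\mathsf M$ whose steps are $y\mapsto x^{-1}yx$, with $x$ a left divisor of $\bc$. Such an $x$ is also a left divisor of $y$. So each step is again of the form \eqref{eq:cyclic}.
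\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The positivity of $\beta_f$ is known (see \cite{Tri,JKLT}), and we recall the argument. Lift the map $\D\to\mathfrak h/W$ to a Puiseux series $Z(z)$ with values in $\mathfrak h$. For each root $\alpha$, the series $\alpha(Z)$ is non-zero and has positive order. Its argument therefore increases strictly along a small circle. After a small perturbation of this path, $\operatorname{Re}Z$ crosses the walls one at a time, and $Z$ passes each complex hyperplane counter-clockwise. Each crossing contributes a positive standard generator.

Now use the handle extension of Proposition~\ref{prop:basis}. The class $\beta_f$ is represented by the loop $\partial\D\times\{0\}$ in the complement of $C$. For small $\delta$, this loop is homotopic to the boundary of the line $L_r$ over $\D$. That boundary is the ordered product of the meridians of the distinguished collection $(L_1,\dots,L_\nu,\Delta_1,\dots,\Delta_\mu)$ from \eqref{eq:SOD}.

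The two ends of the $a^{\text{th}}$ matching path collide at a smooth point of $C$. So $\Delta_a$ and $D_a$ have the same meridian in the complement of $C$. Call its image in the Artin group $t_a$. Then $\beta_f$ is the class of $w=\bc\,t_1\cdots t_\mu\in\bc\,\mathsf M$. By Proposition~\ref{prop:basis} and Lemmas~\ref{lem:merge} and \ref{lem:rotate},
\[
\F(f)\simeq\Fil(D_1,\dots,D_\mu)\simeq\K\big(\F(g),D_1,\dots,D_\mu\big)\simeq\K(w).
\]
If the word $\bi$ represents $\beta_f$, then Lemma~\ref{lem:conj} and Proposition~\ref{prop:tilt} give
\[
\K(w)\simeq\K(\sigma_{i_1}\cdots\sigma_{i_\ell})\simeq\perf(B_\bi).\qedhere
\]
\end{proof}

\end{document}
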